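\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[lem]{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Growth of periodic Grigorchuk groups: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erschler and Zheng found the volume exponent $\alpha_0\approx0.7674$ of the first Grigorchuk group by constructing random walks with non-trivial Poisson boundary and nearly optimal tails. We give a short proof of their theorem, for a larger class of Grigorchuk groups and with a logarithmic loss in place of a small power. The heat kernel analysis is replaced by the observation that certain digits of a randomly moved ray are independent fair bits. The same estimate shows that the growth of the first Grigorchuk group is equivalent to $\exp(r^{\alpha_0})$.
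\end{abstract}

\maketitle

\section{Introduction}

Given a group $\Gamma$ with a finite symmetric generating set $S$, write $|g|$ for the word length and $v_{\Gamma,S}(r)$ for the number of elements of length at most $r$. Grigorchuk \cite{G84} showed that this function can be both superpolynomial and subexponential. His groups $G_\omega$ act on the rooted binary tree, have four generators $S=\{a,b,c,d\}$, and depend on a string $\omega=\omega_0\omega_1\ldots$ in the letters $\mathbf0,\mathbf1,\mathbf2$. The string $(\mathbf{012})^\infty$ gives the \emph{first Grigorchuk group} $G_{012}$ of \cite{G80}.

Let $\lambda_0$ be the positive root of $X^3-X^2-2X-4$, and put $\alpha_0=\log2/\log\lambda_0\approx0.7674$. Bartholdi \cite{B98} proved that
\begin{equation}\label{eq:upper}
v_{G_{012},S}(r)\le\exp(Cr^{\alpha_0});
\end{equation}
see also Muchnik and Pak \cite{MP}. Grigorchuk's lower bound had exponent $1/2$, and work of Leonov \cite{Leonov}, Bartholdi \cite{B01} and Brieussel \cite{Brieussel} raised it to $0.5207$. Erschler and Zheng \cite{EZ} then showed that $\alpha_0$ is the true exponent; see also the lecture notes \cite{Z}.

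Their theorem is about random walks. A probability measure $\mu$ on $\Gamma$ is \emph{non-degenerate} if every element is a product of elements of its support. Such a measure has \emph{non-trivial Poisson boundary} if some non-constant bounded function $f$ is harmonic, meaning that $f(g)=\sum_hf(gh)\mu(h)$ for all $g$. If moreover the entropy $H(\mu)=-\sum_g\mu(g)\log\mu(g)$ is finite, then an upper bound on the tail of $\mu$ gives a lower bound on growth. The purpose of this paper is to construct such measures by a short and elementary argument.

\begin{theorem}\label{thm:first}
The group $G=G_{012}$ carries a non-degenerate symmetric probability measure $\mu$ with finite entropy and non-trivial Poisson boundary such that, for some $C>0$ and all $r\ge2$,
\[
\mu(\{g:|g|\ge r\})\le Cr^{-\alpha_0}\log^6r.
\]
Consequently $v_{G,S}(r)\ge\exp(\kappa r^{\alpha_0}/\log^7r)$ for some $\kappa>0$ and all $r\ge2$.
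\end{theorem}

This contains \cite[Theorem A]{EZ}, where the logarithmic factors are replaced by $r^\epsilon$ and the measure depends on $\epsilon>0$. With \eqref{eq:upper} it gives $\log\log v_{G,S}(r)/\log r\to\alpha_0$.

For a general string $\omega$, let $L_n$ be the sum of the entries of $M_{\omega_0}\cdots M_{\omega_{n-1}}$, where
\[
M_{\mathbf0}=\begin{bmatrix}2&0&1\\0&2&1\\0&0&1\end{bmatrix},\quad
M_{\mathbf1}=\begin{bmatrix}2&1&0\\0&1&0\\0&1&2\end{bmatrix},\quad
M_{\mathbf2}=\begin{bmatrix}1&0&0\\1&2&0\\1&0&2\end{bmatrix}.
\]
In particular $L_0=3$. We say that $\omega$ satisfies \emph{Assumption} $(\mathrm R(D))$ if it is not eventually constant and has no run of $D$ consecutive letters $\mathbf2$.

\begin{theorem}\label{thm:general}
Under Assumption $(\mathrm R(D))$, the group $G_\omega$ carries a non-degenerate symmetric probability measure $\mu$ with finite entropy and non-trivial Poisson boundary such that, for all $n\ge0$,
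\[
\mu(\{g:|g|>L_n\})\le2^{D+3}(n+1)^{3D}\,2^{-n}.
\]
Consequently $v_{G_\omega,S}(L_n)\ge\exp(\kappa2^n/n^{3D+1})$ for some $\kappa>0$ and all $n\ge1$.
\end{theorem}

The general result of Erschler and Zheng \cite[Theorem 8.3]{EZ} has the bounds $C(D,\epsilon)2^{-(1-\epsilon)n}$ and $\exp(\kappa2^{(1-\epsilon)n})$.\footnote{The arXiv text prints these bounds with $n$ in place of $2^n$. We quote the stronger form, which is the one proved and applied there.} It assumes that each block $\omega_{kD}\ldots\omega_{kD+D-1}$ contains $\mathbf{201}$ or $\mathbf{211}$. That assumption implies $(\mathrm R(2D))$, so their result is contained in Theorem \ref{thm:general}.

The estimate behind these theorems has a second application, which as far as we know is new. It removes the loss in the volume bound altogether.

\begin{theorem}\label{thm:sharp}
Suppose that, for some $D$, any $D$ consecutive letters of $\omega$ include $\mathbf0$, $\mathbf1$ and $\mathbf2$. Then $v_{G_\omega,S}(L_n)\ge\exp(\kappa2^n)$ for some $\kappa>0$ and all $n\ge0$. In particular, in view of \eqref{eq:upper}, there are $\kappa,C>0$ such that for all $r\ge1$,
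\[
\exp(\kappa r^{\alpha_0})\le v_{G_{012},S}(r)\le\exp(Cr^{\alpha_0}).
\]
\end{theorem}

\subsection{Sketch of the argument and relation to earlier work}

The germ of $g\in G_\omega$ at a ray $x$ has one of four types $1,b,c,d$. Give it the sign $+1$ in the first two cases and $-1$ in the other two. If the sign at $1^\infty$ stabilizes along a random walk, then the Poisson boundary is non-trivial. This method is due to Erschler \cite{E04} and is developed in \cite[Section 3]{EZ}.

As in \cite{EZ}, the steps of the walk are built from elements $g_j$ of length $O(L_j)$, which come from the substitutions of Bartholdi and Erschler \cite{BE1,BE2}. The element $g_j$ keeps the first $j$ digits of every ray and changes the next one. If $\omega_{j-1}\ne\mathbf2$, all its signs are $+1$ and we call the level $j$ good. Otherwise it has sign $-1$ at some rays, but only at rays whose digits after position $j+1$ all equal $1$.

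Random products $g_n^{\varepsilon_n}\cdots g_1^{\varepsilon_1}$, the quasi-cubic measures of \cite{EZ}, change the sign too often. Erschler and Zheng correct this by modifying the bad factors in the top $O(\log n)$ levels, using random conjugations by elements of rigid stabilizers. They then bound the Green function of the induced walk on the Schreier graph, by isoperimetric inequalities and off-diagonal heat kernel estimates for jump processes.

We simply leave these factors out. A step of scale $n$ uses the levels $1,\ldots,n$ and the next $k_n$ good levels, starting from the top. The analysis rests on one observation: each level $i$ that has occurred in the past makes digit $i+1$ of the current ray a fair bit, and these bits are independent. So each past level above $j$ halves the bound on the probability that $g_j$ changes the sign. Let scale $n$ have probability $2^{-n-1}$. While the largest scale so far is $m$, the walk makes about $2^{m-n}$ steps of scale $n\le m$, and each changes the sign with probability $O(2^{n-m-k_m})$. The expected number of sign changes is therefore $O(\sum_m(m+1)2^{-k_m})$, which is finite for $k_m\approx3\log_2m$.

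The observation on digits, Lemma \ref{lem:digits}, is a variant of the cube independence lemma \cite[Lemma 5.6]{EZ}, applied to the whole trajectory instead of a single step. Keeping track of the largest scale so far is a familiar device, used for instance in \cite{FHTV}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the known ingredients, with proofs. Section \ref{sec:signs} gives the main estimate, and Section \ref{sec:boundary} deduces Theorems \ref{thm:first} and \ref{thm:general}. Beyond basic probability, these sections rely only on the entropy criterion and Shannon's theorem for random walks. Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}; it is not needed for the other two theorems. Section \ref{sec:final} records two questions.

\medskip
\emph{Conventions.}
\begin{itemize}
\item Groups act on the right, and $x\cdot g$ is the image of $x$ under $g$.
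\item For a random group element $X$, we write $X_1,X_2,\ldots$ for independent copies of $X$, and $W_t=X_1\cdots X_t$, with $W_0=1$.
\item A \emph{fair bit} is a uniform random element of $\{0,1\}$.
\item The positive constants $C$ and $\kappa$ may change from line to line.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Poisson boundary and growth}

Let $X$ have a non-degenerate law $\mu$ of finite entropy on a finitely generated group $\Gamma$, and let $\mu^{(t)}$ be the law of $W_t$. By Kaimanovich--Vershik \cite{KV} and Derriennic \cite{D}, the variables $-\frac1t\log\mu^{(t)}(W_t)$ converge almost surely to a constant $\mathbf h$ (Shannon's theorem), and $\mathbf h>0$ exactly when the Poisson boundary is non-trivial (the entropy criterion). The following consequence is a form of \cite[Lemma 2.1]{EZ}, which goes back to \cite{E04}.

\begin{lem}\label{lem:growth}
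If the Poisson boundary is non-trivial, then there is $\kappa>0$ such that for all $r\ge1$,
\[
\log v_{\Gamma,S}(r)\ge\frac{\kappa r}{\E\min\{|X|,r\}}.
\]
\end{lem}

\begin{proof}
Let $t$ be the integer part of $r/(2\E\min\{|X|,r\})$. The function $\min\{|\cdot|,r\}$ is subadditive, so Markov's inequality gives $\PP(|W_t|>r)\le1/2$. If $t$ is large, then $\mu^{(t)}(W_t)\le e^{-\mathbf ht/2}$ with probability at least $3/4$. The ball of radius $r$ then contains a set of $\mu^{(t)}$-measure at least $1/4$ whose points have mass at most $e^{-\mathbf ht/2}$. Hence $v_{\Gamma,S}(r)\ge\frac14e^{\mathbf ht/2}$. For bounded $t$ use $v_{\Gamma,S}(r)\ge2$.
\end{proof}

\subsection{Grigorchuk groups and signs of germs}

The vertices of the rooted binary tree are the finite words in $0,1$, and its \emph{rays} are the infinite words $x=x_1x_2\ldots$. Put $o=1^\infty$. The \emph{section} $g|_v$ of an automorphism $g$ at a vertex $v$ is defined by $(vx)\cdot g=(v\cdot g)(x\cdot g|_v)$, so that
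\begin{equation}\label{eq:sections}
(gh)|_v=g|_v\,h|_{v\cdot g}.
\end{equation}
We write $(g,h)$ for the automorphism that fixes the vertices $0$ and $1$ and has sections $g$ and $h$ there. The automorphism $a$ changes the first digit and no other. Thus $a(g,h)a=(h,g)$.

Let $V=\{1,b,c,d\}$ be the Klein four-group. The letters $\mathbf0,\mathbf1,\mathbf2$ stand for the homomorphisms from $V$ onto $\{1,a\}$ that kill $d,c,b$ respectively. For $s\in V$ and $n\ge0$ define automorphisms recursively by
\[
s^{(n)}=\bigl(\omega_n(s),s^{(n+1)}\bigr).
\]
The section of $s^{(n)}$ is $s^{(n+m)}$ at $1^m$, is $\omega_{n+m}(s)$ at $1^m0$, and is trivial at all other vertices. We assume throughout that $\omega$ is not eventually constant. Then each map $s\mapsto s^{(n)}$ is an injective homomorphism. We identify $s$ with $s^{(0)}$, and $G=G_\omega$ is the group generated by $S=\{a,b,c,d\}$.

\begin{lem}\label{lem:germ}
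For each $g\in G$ and each ray $x$ there is a unique $s=\Phi(g,x)\in V$ such that $g|_{x_1\ldots x_n}=s^{(n)}$ for all large $n$. Moreover $\Phi(gh,x)=\Phi(g,x)\Phi(h,x\cdot g)$.
\end{lem}

\begin{proof}
Uniqueness follows from injectivity. For generators, take $\Phi(s,o)=s$ when $s\in\{b,c,d\}$, and $\Phi=1$ in all other cases. Existence for products and the formula both follow from \eqref{eq:sections}.
\end{proof}

Define the \emph{sign} $\sigma(g,x)$ to be $1$ if $\Phi(g,x)\in\{1,b\}$ and $-1$ otherwise. Then
\begin{equation}\label{eq:cocycle}
\sigma(gh,x)=\sigma(g,x)\,\sigma(h,x\cdot g).
\end{equation}
For $z\in S$, we have $\sigma(z,x)=-1$ exactly when $z\in\{c,d\}$ and $x=o$.

\subsection{Substitutions and their lengths}

\begin{lem}\label{lem:length}
We have $2L_n\le L_{n+1}\le3L_n$ for all $n$. If $\omega=(\mathbf{012})^\infty$, then $L_n\le3\lambda_0^n$.
\end{lem}

\begin{proof}
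The row vector $(\ell_b,\ell_c,\ell_d)=(1,1,1)M_{\omega_0}\cdots M_{\omega_{n-1}}$ has sum $L_n$. Put $u_s(n)=L_n-2\ell_s$; these three numbers also have sum $L_n$. If $\omega_n$ kills $s\in\{b,c,d\}$, then multiplication by $M_{\omega_n}$ replaces $\ell_s$ by $L_n$ and doubles the other two entries. Hence, for $s'\ne s$,
\begin{equation}\label{eq:defect}
L_{n+1}=2L_n+u_s(n),\quad u_s(n+1)=u_s(n),\quad u_{s'}(n+1)=2u_{s'}(n)+u_s(n).
\end{equation}
The three numbers start at $1$, so they stay positive, and the first claim follows.

For $(\mathbf{012})^\infty$ the entries are replaced in cyclic order, so $L_{n+1}=L_n+2L_{n-1}+4L_{n-2}$ for $n\ge2$. The sequence $3\lambda_0^n$ obeys the same recursion and dominates the initial values $3,7,17$.
\end{proof}

Call a level $j\ge1$ \emph{good} if $\omega_{j-1}\ne\mathbf2$, and \emph{bad} otherwise. The elements in the next lemma are those of \cite[Section 7.2]{EZ}.

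\begin{lem}\label{lem:elements}
For each $j\ge1$ there is $g_j\in G$ with $|g_j|\le2L_j$ such that, for $g=g_j^{\pm1}$:
\begin{enumerate}
\item[(i)] $g$ keeps the first $j$ digits of every ray and changes digit $j+1$;
\item[(ii)] if $\sigma(g,x)=-1$, then $j$ is bad and $x_{i+1}=1$ for all $i>j$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider words in the three letters $ab,ac,ad$. For $i\in\{\mathbf0,\mathbf1,\mathbf2\}$, let $\zeta_i$ be the substitution that sends $as$ to $as\,as$ if $i(s)=a$, and to $as'\,as\,as''$ if $i(s)=1$. Here $\{s,s',s''\}=\{b,c,d\}$, and the order of $s',s''$ does not matter. The columns of $M_i$ count the letters of $\zeta_i(ab)$, $\zeta_i(ac)$ and $\zeta_i(ad)$. For a word $w$, let $w^{(n)}$ be the automorphism obtained by reading each $s$ as $s^{(n)}$.

The map $\Delta(g)=(aga,g)$ is a homomorphism, and $\tau=(a,a)a$ is an involution that commutes with its image. With superscripts $(n)$ understood in the leftmost terms and $(n+1)$ in the others,
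\begin{align*}
as\,as&=(s,a)(a,s)=\Delta(as)&&\text{if }\omega_n(s)=a,\\
as'\,as\,as''&=(s',a)(1,s)(s'',a)a=(s,asa)a=\Delta(as)\tau&&\text{if }\omega_n(s)=1.
\end{align*}
Thus $\zeta_{\omega_n}(w)^{(n)}=\Delta(w^{(n+1)})$ whenever $w$ has an even number of letters of the second kind.

Take $s=b$ if $j$ is good and $s=c$ if $j$ is bad, so that $\omega_{j-1}(s)=a$. Put
\[
g_j=\bigl(\zeta_{\omega_0}\circ\cdots\circ\zeta_{\omega_{j-1}}(as)\bigr)^{(0)}.
\]
This word has at most $L_j$ letters, so $|g_j|\le2L_j$. The parity condition holds at the first substitution by the choice of $s$, and at the later ones because the word is then a square. Hence $g_j=\Delta^j(as^{(j)})$.

By induction on $j$, an automorphism $\Delta^j(h)$ fixes all vertices of length $j$, and its sections there are $h$ or $aha$. So the sections of $g_j^{\pm1}$ at these vertices are $as^{(j)}$ or $s^{(j)}a$, which gives (i). The description of the sections of $s^{(j)}$ now shows that $\Phi(g_j^{\pm1},x)\in\{1,s\}$, and that the value $s$ requires $x_{j+2}x_{j+3}\ldots=1^\infty$. This gives (ii).
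\end{proof}

\section{Sign changes along random words}\label{sec:signs}

From now on $\omega$ satisfies $(\mathrm R(D))$. A \emph{random word} is a finite product in which each factor is either a fixed generator or has the form $g_j^{\varepsilon}$ or $g_j^{-\varepsilon}$, where the exponents $\varepsilon$ of different factors are independent fair bits. We say that $g_j^{\pm\varepsilon}$ has level $j$.

\begin{lem}\label{lem:digits}
Let $Z$ be a random word, and let $I$ be a set of levels that occur in $Z$. For every ray $x$, the digits of $x\cdot Z$ in the positions $i+1$, $i\in I$, are independent fair bits.
\end{lem}

\begin{proof}
Choose one factor of each level $i\in I$, and condition on the exponents of all other factors. It suffices to show that the map $\{0,1\}^I\to\{0,1\}^I$ from the chosen exponents to the digits in question is injective.

Take two choices of exponents, and let $i$ be the smallest level at which they differ. Factors of level greater than $i$ act trivially on vertices of length $i+1$. On these vertices the two products therefore act as $hh'$ and $hg_i^{\pm1}h'$, with the same $h$ and $h'$. By Lemma \ref{lem:elements}(i), $g_i^{\pm1}$ sends each such vertex to its sibling, and $h'$ sends siblings to siblings. So the two images of $x$ differ in digit $i+1$.
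\end{proof}

We now define the steps of the walk. They depend on integers $k_n\ge0$, on a random integer $N\ge0$ called the \emph{scale}, and on a random generator $z\in S$ called the \emph{middle letter}. Let
\[
J_n=\{1,\ldots,n\}\cup\{\text{the first $k_n$ good levels greater than }n\}.
\]
Given $N=n$, let $Q$ and $R$ be independent copies of the random word $\prod_{j\in J_n}g_j^{\varepsilon_j}$, in which the levels \emph{decrease} from left to right. With $z$ independent of $(N,Q,R)$, put
\begin{equation}\label{eq:step}
X=Q\,z\,R^{-1}.
\end{equation}
The ingredients of $X_t$ are denoted by $N_t,Q_t,z_t,R_t$. By $(\mathrm R(D))$, no level in $J_n$ exceeds $n+Dk_n$. Lemmas \ref{lem:length} and \ref{lem:elements} therefore give
\begin{equation}\label{eq:steplength}
|X|\le1+4\sum_{j=1}^{N+Dk_N}L_j\le8L_{N+Dk_N}.
\end{equation}

\begin{prop}\label{prop:main}
For every ray $x$ and every $T\in\mathbb N\cup\{\infty\}$, the expected number of times $1\le t\le T$ with $\sigma(W_t,x)\ne\sigma(W_{t-1},x)$ is at most
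\begin{equation}\label{eq:main}
4\sum_m2^{-m-k_m}\,\E\bigl[2^N\mathbf1_{\{N\le m\}}\bigr]\,\min\Bigl\{T,\frac1{\PP(N>m)}\Bigr\},
\end{equation}
where $m$ runs over the values of $N$, and $1/0=\infty$.
\end{prop}

\begin{proof}
Fix $t$, and condition on all scales and middle letters, so that $W_t$ is a random word. Let $n=N_t$ and $m=\max\{N_1,\ldots,N_t\}$. If the sign changes at time $t$, then by \eqref{eq:cocycle} some factor $\gamma$ of $X_t$ has $\sigma(\gamma,x\cdot Z)=-1$, where $Z$ is the part of $W_t$ to the left of $\gamma$.

Let $j$ be the level of a factor $\gamma$ of $X_t$, with $j=0$ for the middle letter. If $j>n$, then $j$ is good and $\gamma$ has sign $1$ at every ray. If $j\le n$, then $\sigma(\gamma,x\cdot Z)=-1$ forces digit $i+1$ of $x\cdot Z$ to equal $1$ for all $i>j$. Every level of $J_m$ greater than $j$ occurs in $Z$: it occurs in an earlier step if $m>n$, and in $Q_t$ to the left of $\gamma$ if $m=n$. There are $m-j+k_m$ such levels, so Lemma \ref{lem:digits} bounds the probability of $\sigma(\gamma,x\cdot Z)=-1$ by $2^{j-m-k_m}$. Each level occurs at most twice in $X_t$. The conditional probability of a sign change at time $t$ is thus at most
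\[
2\sum_{j=0}^n2^{j-m-k_m}\le4\cdot2^{n-m-k_m}.
\]

A given pair $n\le m$ arises at time $t$ with probability at most $\PP(N=n)\PP(N\le m)^{t-1}$, and
\[
\sum_{t=1}^T\PP(N\le m)^{t-1}\le\min\Bigl\{T,\frac1{\PP(N>m)}\Bigr\}.
\]
Summing over $t$, $n$ and $m$ gives \eqref{eq:main}.
\end{proof}

\section{A measure with non-trivial Poisson boundary}\label{sec:boundary}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\mu$ be the law of the step \eqref{eq:step} with
\[
\PP(N=n)=2^{-n-1},\qquad k_n=\lceil3\log_2(n+1)\rceil,\qquad z\text{ uniform on }S.
\]
It is symmetric because $X^{-1}=RzQ^{-1}$, and non-degenerate because $X=z$ when $N=0$. Given $N=n$, the step takes at most $4^{n+k_n+1}$ values. Hence
\[
H(\mu)\le H(N)+\E[N+k_N+1]\log4<\infty.
\]

\emph{The boundary.} Here $\E[2^N\mathbf1_{\{N\le m\}}]=(m+1)/2$ and $\PP(N>m)=2^{-m-1}$. For $T=\infty$ the bound \eqref{eq:main} becomes
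\[
4\sum_{m\ge0}(m+1)2^{-k_m}\le4\sum_{m\ge0}(m+1)^{-2}<\infty.
\]
So for every $g\in G$ the sign $\sigma(gW_t,o)=\sigma(g,o)\sigma(W_t,o\cdot g)$ is almost surely eventually constant. The function
\[
f(g)=\E\Bigl[\lim_{t\to\infty}\sigma(gW_t,o)\Bigr]
\]
is bounded, and conditioning on $X_1$ shows that it is harmonic. If $\xi=\lim_t\sigma(W_t,o)$, then $f(W_t)=\E[\xi\mid X_1,\ldots,X_t]$ tends almost surely to $\xi=\pm1$. Thus $f$ is not identically zero. Since $c$ fixes $o$ and $\sigma(c,o)=-1$, we have $f(cg)=-f(g)$. Therefore $f$ is not constant.

\emph{The tail.} By \eqref{eq:steplength} and Lemma \ref{lem:length}, $|X|\le L_{N+Dk_N+3}$. As $(k_n)$ is non-decreasing, $|X|>L_n$ implies $N>n-Dk_n-3$. Hence
\[
\PP(|X|>L_n)\le2^{Dk_n+3-n}\le2^{D+3}(n+1)^{3D}2^{-n}.
\]

\emph{The volume.} For $m\le n$ we have $L_m\le2^{m-n}L_n$. The tail bound then gives, for $n\ge1$,
\[
\E\min\{|X|,L_n\}\le L_0+\sum_{m=0}^{n-1}L_{m+1}\PP(|X|>L_m)\le Cn^{3D+1}2^{-n}L_n.
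\]
It remains to apply Lemma \ref{lem:growth} with $r=L_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
The string $(\mathbf{012})^\infty$ satisfies $(\mathrm R(2))$. It is enough to treat large $r$. Let $n$ be the largest integer with $3\lambda_0^n<r$. Then $L_n<r$ by Lemma \ref{lem:length}, while $2^n=(\lambda_0^n)^{\alpha_0}\ge\kappa r^{\alpha_0}$ and $n+1\le C\log r$. Both bounds follow from Theorem \ref{thm:general} with $D=2$.
\end{proof}

\section{A sharp volume lower estimate}\label{sec:sharp}

To estimate a single ball we may let the steps depend on its radius. When $L_n$ grows exponentially faster than $2^n$, the small scales contribute little to the length of the walk, so $k_n$ can be large at those scales. We then recover most of the middle letters from the endpoint of the walk. They play the role of the lamps in the lower bound for permutational wreath products in \cite{BE1}, and the count that allows for errors is the usual one from coding theory.

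In this section $\omega$ satisfies the hypothesis of Theorem \ref{thm:sharp}, and hence $(\mathrm R(D))$.

\begin{lem}\label{lem:rate}
Let $\rho=2(7/6)^{1/D}$. Then $L_n\le\frac76\rho^{\,n-p}L_p$ for all $n\le p$.
\end{lem}

\begin{proof}
In the notation of \eqref{eq:defect}, choose $s$ with $u_s(n)\ge L_n/3$. Let $i\ge n$ be the first index with $\omega_i(s)=1$, so that $i<n+D$. By \eqref{eq:defect}, $u_s(i)\ge2^{i-n}L_n/3$, and therefore $L_{i+1}=2L_i+u_s(i)\ge\frac76\,2^{i+1-n}L_n$. Since $L$ at least doubles at each step, $L_{n+D}\ge\rho^DL_n$. Iterating gives $L_p\ge2^{p-n}(7/6)^{\lfloor(p-n)/D\rfloor}L_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix $\delta\in(0,1)$ with $2\cdot3^{2D\delta}<\rho$. Put $B=\sum_{i\ge0}2^{-\delta i}$, and fix an integer $K$ with $8B(1+B)2^{-K}\le1/32$. For a large integer $p$, let $T=2^p$. Take steps \eqref{eq:step} with $z$ uniform on $\{b,c\}$, with $0\le N\le p$, and with
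\[
\PP(N\ge n)=2^{-n-\delta(p-n)}\quad(1\le n\le p),\qquad k_n=K+\lceil2\delta(p-n)\rceil\quad(0\le n\le p).
\]

\emph{Length.} We have $\PP(N=n)\le2^{-n}$ and $L_{n+Dk_n}\le3^{Dk_n}L_n$. By \eqref{eq:steplength} and Lemma \ref{lem:rate},
\[
\E|W_T|\le8\sum_{n=0}^p2^{p-n}3^{Dk_n}L_n\le CL_p\sum_{n=0}^p\Bigl(\frac{2\cdot3^{2D\delta}}{\rho}\Bigr)^{p-n}\le C_1L_p,
\]
where $C_1$ does not depend on $p$.

\emph{Signs.} We have $\E2^N\le1+B$, and $\min\{T,1/\PP(N>m)\}\le2^{m+1+\delta(p-m)}$ for $0\le m\le p$. So \eqref{eq:main} is at most $8B(1+B)2^{-K}\le1/32$. Put $Y_t=R_t^{-1}X_{t+1}\cdots X_T$, and call a time $t\in\{1,\ldots,T\}$ an \emph{error} if $\sigma(Y_t,o)=-1$. If $N_t=0$, then $R_t$ involves only good levels, so
\[
\sigma(Y_t,o)=\sigma(X_{t+1}\cdots X_T,\,o\cdot R_t^{-1}).
\]
The steps after time $t$ are independent of $(N_t,R_t)$. Proposition \ref{prop:main} therefore shows that $t$ is an error with probability at most $\PP(N\ge1)+1/32$. For large $p$ this is at most $1/16$.

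\emph{Counting.} By Markov's inequality, with probability at least $1/2$ there are at most $T/4$ errors and $|W_T|\le4C_1L_p$. Hence we can fix all $Q_t$ and $R_t$ so that at least $2^{T-1}$ sequences $(z_t)\in\{b,c\}^T$ have both properties.

Such a sequence is determined by $W_T$ and the set of errors. Indeed, once $z_1,\ldots,z_{t-1}$ are known, so is $z_tY_t=(W_{t-1}Q_t)^{-1}W_T$. As $z_t$ fixes $o$, we have $\sigma(z_tY_t,o)=\sigma(z_t,o)\sigma(Y_t,o)$. The set of errors gives $\sigma(Y_t,o)$, and $\sigma(z_t,o)$ tells $b$ from $c$.

The number of possible sets of errors is at most
\[
\sum_{i\le T/4}\binom Ti\le3^{T/4}\Bigl(1+\frac13\Bigr)^T\le\Bigl(\frac95\Bigr)^T.
\]
It follows that $v_{G,S}(4C_1L_p)\ge\frac12(10/9)^{2^p}$ for all large $p$. Fix $i\ge0$ with $2^i\ge4C_1$. Then $L_{p+i}\ge4C_1L_p$, so $v_{G,S}(L_n)\ge\exp(\kappa2^n)$ for large $n$, and for all $n$ after decreasing $\kappa$. For $G_{012}$ take $D=3$, and choose $n$ in terms of $r$ as in the proof of Theorem \ref{thm:first}.
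\end{proof}

The next corollary refines \cite[Theorem B]{EZ}, which identifies the exponent.

\begin{cor}
Let $\omega$ have period $q$ and contain all three letters. Let $\lambda$ be the spectral radius of $M_{\omega_0}\cdots M_{\omega_{q-1}}$, and let $\alpha=q\log2/\log\lambda$. Then there are $\kappa,C>0$ such that $\exp(\kappa r^\alpha)\le v_{G_\omega,S}(r)\le\exp(Cr^\alpha)$ for all $r\ge1$.
\end{cor}

\begin{proof}
Each of $ab,ac,ad$ survives every substitution, and within a period it produces all three letters. So the matrix is positive, and the Perron--Frobenius theorem gives $L_{qm}\le C\lambda^m$. The lower bound follows from Theorem \ref{thm:sharp} with $D=q$. For the upper bound, $G_\omega$ is a subgroup of its permutational wreath product with $\mathbb Z/2\mathbb Z$ over the orbit of $o$. The growth of that group is equivalent to $\exp(r^\alpha)$ by \cite[Proposition 4.4]{BE2}.
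\end{proof}

\section{Final remarks and questions}\label{sec:final}

\subsection{The logarithm in the tail}

The exponent $\alpha_0$ in the tail bound of Theorem \ref{thm:first} cannot be increased, by Lemma \ref{lem:growth} and \eqref{eq:upper}. We have not tried to optimize the power of the logarithm.

\begin{ques}
For which real $\theta$ does $G_{012}$ carry a non-degenerate symmetric measure with finite entropy, non-trivial Poisson boundary and tail $O(r^{-\alpha_0}\log^\theta r)$?
\end{ques}

\subsection{Strings with long runs}

Permuting $\mathbf0,\mathbf1,\mathbf2$ only renames the generators and does not change $L_n$. Theorem \ref{thm:general} therefore applies to any string that is not eventually constant and in which some letter has bounded runs. It does not cover strings in which all three letters have unbounded runs.

\begin{ques}
Is $\log v_{G_\omega,S}(L_n)\ge2^{n-o(n)}$ for every $\omega$ that is not eventually constant?
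\end{ques}

\end{document}
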